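\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IF}{\mathbb F}
\newcommand{\IL}{\mathbb L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fo}{\mathfrak o}
\newcommand{\tR}{\widetilde R}
\newcommand{\tM}{\widetilde M}
\newcommand{\tC}{\widetilde C}
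\newcommand{\sw}{\mathsf w}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfs}{\mathsf s}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\title[Kauffman polynomials and orthogonal sheaves]{Kauffman polynomials, orthogonal sheaves and motivic invariants of algebraic links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The two-variable Kauffman polynomial of the link of any reduced plane curve singularity is identified with a weighted count of fractional ideals carrying an alternating form. This is an orthogonal counterpart of the conjecture of Oblomkov and Shende on HOMFLY polynomials. The identity holds over finite fields of odd characteristic, and over $\IC$ for virtual Poincar\'e polynomials. The count has a refinement which is an equisingularity invariant. The proof uses modifications of orthogonal bundles along the curve, on which blowing down is shown to act as the ribbon twist of $U_v(\mathfrak{so}_{2n})$.
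\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Oblomkov and Shende \cite{OS} conjectured that the HOMFLY polynomial of the link of a plane curve singularity can be read off from the ideals of its local ring. Diaconescu, Shende and Vafa \cite{DSV} explained this by large $N$ duality for $U(N)$ Chern-Simons theory. Diaconescu, Hua and Soibelman \cite{DHS} turned the count of ideals into a count of framed stable pairs on a Calabi-Yau threefold, and Maulik \cite{Maulik} then proved the conjecture. The broader aim stated in \cite{DHS} is a motivic theory of knot invariants.

There is a second classical two-variable link polynomial. The Kauffman polynomial \cite{Kauffman} packages the quantum invariants of the orthogonal and symplectic groups. Large $N$ duality relates it to an orientifold of the conifold \cite{SV,BFM,Marino}, and a homological refinement was proposed in \cite{GW}. As far as we know, no formula for it in terms of sheaves on a singular curve has been proved or conjectured. Changing the weight in the formula of \cite{OS} to another function of the number of generators cannot work. The ideals of $y^2=x^{2j+1}$ have at most two generators, whereas the $a$-span of the Kauffman polynomial of its link grows linearly in $j$.

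This paper proves such a formula for all algebraic links. The missing datum is an \emph{alternating form} on the ideal, and the variable $a$ records its rank. An ideal with such a form gives a rank two orthogonal sheaf on the curve, which is the kind of object one expects from an orientifold. The precise statements follow.

\subsection{Ideals and the HOMFLY polynomial}

Let $R$ be the local ring of the singularity and $\tR$ its normalization. In \cite{OS,Maulik} an ideal of $R$ with $m$ generators contributes $(1-a^2)^m$ times a monomial recording its colength, and the contributions are summed by Euler characteristic. A homological refinement was conjectured in \cite{ORS}, to which Su \cite{Su} has recently given a counterexample.

A second model counts, over a finite field, the $R$-submodules of $\tR$ which generate $\tR$. It was introduced by Cherednik and Philipp \cite{CP} and compared with the first one by Kivinen and Trinh \cite{KT}. Cherednik \cite{ChInst} rewrote it as a count of ideals containing the conductor, and Oblomkov \cite{Ob} evaluated it for every branch by elliptic Hall operators. All these results concern the groups $GL(N)$. We use the modules of the second model.

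\subsection{Ideals with alternating forms}\label{mainsect}

Let $k=\IF_q$ with $q$ odd, and put
\[
v=q^{1/2},\qquad z=v-v^{-1},\qquad \CO=k[[x,y]],\qquad S={\rm Spec}\,\CO .
\]
Let $C\subset S$ be a reduced curve with ring $R=\CO/(f)$. All curves will be \emph{split}, meaning that $\tR$ is a product of $b$ copies of $k[[s]]$. Write $\CK$ for the total ring of fractions, $\fm$ for the maximal ideal, $\fc=(R:\tR)$ for the conductor, and $\delta=\dim \tR/R$.

The \emph{type} of $C$ consists of the multiplicity sequences of its branches and their pairwise intersection numbers. It is also the type of a complex germ \cite{Campillo}, whose link will be denoted by $K_C$. Every algebraic link arises in this way for all large $q$.

We use the Dubrovnik form of the Kauffman polynomial. Let $\mathsf D$ be the regular isotopy invariant of link diagrams which satisfies
\[
\mathsf D(L_+)-\mathsf D(L_-)=z\big(\mathsf D(L_0)-\mathsf D(L_\infty)\big),
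\]
is multiplied by $a^{-1}$ under a positive curl, and takes the value $F_\circ=1+(a^{-1}-a)/z$ on the circle. Then $F_K(a,z)=a^{\rm writhe}\,\mathsf D$ is an invariant of the oriented link $K$.

Let $\CI(C)$ be the finite set of $R$-submodules $I\subset\tR$ whose largest $\tR$-submodule is $\fc$, and put $\ell(I)=\dim I/\fc$. An \emph{alternating form} on $I$ is a linear function $\omega:\wedge^2_RI\to k$. Its rank $\rk\omega$ is the codimension of its radical, which is finite and even. The form $\omega$ induces a quadratic form
\be\label{eq:quadform}
\bar\omega(\sigma)=\omega(x\sigma,y\sigma),\qquad \sigma\in (I:\fm)/I .
\ee
The dimension $m$ of $(I:\fm)/I$ is the minimal number of generators of $I$. Put
\[
h=m-\tfrac12\rk\bar\omega .
\]
If $\rk\bar\omega$ is odd, put $\varepsilon=0$. If it is even, put $\varepsilon=1$ when the nondegenerate part of $\bar\omega$ is split (or zero), and $\varepsilon=-1$ otherwise. Define
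\be\label{eq:weight}
\sw(I,\omega)=(1-av^{-1})\,(1+\varepsilon\, a v^{2h-1})\prod_{1\le j<h}(1-a^2q^{2j-1}),
\ee
where $j$ runs over integers. The main result is the following.

\begin{theo}\label{main}
For every split reduced plane curve germ $C$ over $\IF_q$, $q$ odd,
\be\label{eq:main}
F_{K_C}(a,z)=\frac{(a/v)^{2\delta-b}}{(q-1)^b}\sum_{I\in\CI(C)}\ \sum_{\omega}\ q^{\ell(I)}\,a^{\rk\omega}\,\sw(I,\omega),
\ee
where $\omega$ runs over all alternating forms on $I$.
\end{theo}

The exponent $2\delta-b$ is the Milnor number of the complex germ minus one, as in \cite{OS}. For knots the sum can be taken over the Hilbert scheme of the conductor.

\begin{coro}\label{knots}
If $C$ is irreducible, then
\[
F_{K_C}(a,z)=\frac{a^{2\delta-1}q^{\delta}}{z}\sum_{\fc\subseteq I\subseteq R}q^{-2\dim R/I}\sum_\omega a^{\rk\omega}\,\sw(I,\omega).
\]
\end{coro}

For the cusp the ideals are $R$ and $\fm$. The zero forms have $h=1$ and $h=2$ respectively, and $\fm$ carries $q-1$ forms of rank two, with $h=3/2$. The sum is
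\[
F_\circ\cdot a^2\big(2+z^2+za-(1+z^2)a^2-za^3\big),
\]
which is the Kauffman polynomial of the trefoil. More examples are given in Section \ref{examples}.

\subsubsection{Refinement}
The colength can be given its own variable. Put
\be\label{eq:refined}
Z_C(T,a)=\sum_{I\in\CI(C)}\sum_\omega T^{\ell(I)}\,(qa^2/T)^{\rk\omega/2}\,\sw(I,\omega).
\ee
The double sum in \eqref{eq:main} is $Z_C(q,a)$.

\begin{theo}\label{refined}
The Laurent polynomial $Z_C(T,a)$ depends only on $q$ and on the type of $C$.
\end{theo}

\subsection{Modifications of orthogonal bundles}

Fix $N=2n\geq 6$. An isotropic line $\xi\subset\CK^N$ determines a Hecke modification of the trivial orthogonal bundle on $S$ along $C$. It also determines an integer $c(\xi)$, which is essentially a local second Chern class. For a parameter $\vt>0$ consider
\[
J(C)=\int \vt^{\,c(\xi)}\,d\xi ,
\]
an integral over the $\tR$-points of a quadric. The definitions are in Section \ref{modsect}. The integral will be evaluated in two ways.

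\begin{theo}\label{hecke}
If $\vt=\vt_0:=v^{N-1}$, then $J(C)=\vt_0^{2\delta}\,F_{K_C}(\vt_0^{-1},z)$.
\end{theo}

\begin{prop}\label{count}
For all $\vt$ and all sufficiently large $N$,
\[
J(C)=\Big(\frac{q^n}{q-1}\Big)^b q^{-\delta}\,Z_C\big(\vt^2q^{2-N},\,v^{1-N}\big).
\]
\end{prop}

Theorem \ref{main} follows from these two statements. Indeed, they give \eqref{eq:main} at $a=v^{1-N}$ for all large even $N$, since then $q^n=v/a$, and both sides of \eqref{eq:main} are Laurent polynomials in $a$.

Theorem \ref{hecke} is proved in Section \ref{skeinsect}, with the blow-up formula deferred to Appendix \ref{appendix}. Proposition \ref{count} is proved in Section \ref{countsect}. There the forms appear through a duality between $\wedge^2I$ and the torsion of $\Sym^2(R:I)$.

Several ideas are borrowed. The induction by blow-ups, with added curves used to detect classes in the solid torus, follows the strategy of \cite{Maulik}. Hecke operators along curves in surfaces go back to \cite{GKV,Kapranov}, see also \cite{BK}. The local Chern class is that of \cite{Wahl}, and counts of bundles on a blow-up over a finite field appear in \cite{Yoshioka}. The use of a symmetry together with a Pieri rule to identify eigenfunctions is modelled on Koornwinder's argument in \cite[VI.6]{MacSym}.

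\subsection{Generalization to motivic invariants}

Let $C$ be a reduced complex plane curve germ. The pairs $(I,\omega)$ with fixed $\ell(I)$, $\rk\omega$, $m$ and $\rk\bar\omega$ form a constructible set $X$. If $\rk\bar\omega$ is even and positive, a square root of the signed discriminant of $\bar\omega$ defines a double cover $\widehat X\to X$. In \eqref{eq:main} replace the number of points of $X$ by its class $[X]$, the sum of $\varepsilon$ over such an $X$ by $[\widehat X]-[X]$, and $q$ by $\IL$.

\begin{coro}\label{motivic}
With these substitutions, \eqref{eq:main} holds after taking virtual Poincar\'e polynomials, with $\IL^{1/2}\mapsto v$.
\end{coro}

\subsection{Outlook and future directions}

Nothing in this subsection is proved here.

\subsubsection{Orientifold stable pairs}
Our formula is a point count, like those of \cite{CP}, rather than an Euler characteristic integral, and we do not construct a stable pair theory on an orientifold. The factor $(1-a^2)^m$ was obtained in \cite{DHS} from extensions by sheaves on the exceptional curve of the conifold. One may ask whether \eqref{eq:weight} comes from self-dual extensions in the same way.

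\subsubsection{Refined invariants and colors}
We expect $Z_C(T,a)$ to agree with the type $D$ refinements of \cite{AS,ChJones} when these are defined. In view of \cite{Su}, an equality with the Poincar\'e polynomial of Kauffman homology should not be taken for granted. Colored Kauffman polynomials should correspond to modules of higher rank.

\section{Modifications of orthogonal bundles along plane curves}\label{modsect}

\subsection{Review of the spherical Hecke algebra}

Let $G$ be the orthogonal group of the split symmetric form $B$ on $k^N$, and $\CQ$ the quadric of isotropic lines. Put $\fo=k[[y]]$. Two self-dual lattices $\Lambda_0,\Lambda_1$ in $k((y))^N$ have a relative position $\pos(\Lambda_0,\Lambda_1)=\lambda$, a partition with at most $n$ parts. This means that $\Lambda_0$ has a hyperbolic basis $e_{\pm i}$ such that the vectors $y^{\mp\lambda_i}e_{\pm i}$ form a basis of $\Lambda_1$.

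Let $\CH$ be the convolution algebra of finitely supported $G(\fo)$-invariant real measures on the set of self-dual lattices. It has a basis of probability measures $[\lambda]$, one on each orbit. It is the part of the spherical Hecke algebra of $SO_N$ fixed by the outer automorphism.

Consider the root system $D_n$ in $\IZ^n$, with Weyl group $W$, Poincar\'e polynomial $W(t)$, and $\rho=(n-1,\dots,1,0)$. The Satake isomorphism identifies the spherical Hecke algebra of $SO_N$ with $\IR[X_1^{\pm1},\dots,X_n^{\pm1}]^W$. By Macdonald's formula \cite{MacSph}, it sends the probability measure on the orbit of a dominant coweight $\lambda$ to
\be\label{eq:macdonald}
\frac{q^{-(\lambda,\rho)}}{W(q^{-1})}\,R_\lambda,\qquad
R_\lambda=\sum_{w\in W}w\Big(X^\lambda\prod_{\alpha>0}\frac{1-q^{-1}X^{-\alpha}}{1-X^{-\alpha}}\Big).
\ee
We identify $\CH$ with its image, the Laurent polynomials invariant under all signed permutations. The total mass of $u\in\CH$ is $u(q^\rho)$. The element $\chi=\sum_i(X_i+X_i^{-1})$ is a multiple of $[1]$, of mass $\chi(q^\rho)=q^{1-n}|\CQ(k)|$.

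Let $\Delta=X^\rho\prod_{\alpha>0}(1-X^{-\alpha})$, and let $\chi_\mu=\Delta^{-1}\sum_w{\rm sgn}(w)X^{w(\mu+\rho)}$ for $\mu\in\IZ^n$. For a partition $\lambda$, let $\sfs_\lambda$ be $\chi_\lambda$ if $\lambda_n=0$, and the sum of $\chi_\lambda$ and its outer conjugate otherwise. The $\sfs_\lambda$ form a basis of $\CH$. Define a pairing and operators by
\[
\langle u,\chi_\mu\rangle=\frac{(\Delta u)(q^{\mu+\rho})}{\Delta(q^\rho)},\qquad
\theta\chi_\mu=v^{(\mu,\mu+2\rho)}\chi_\mu,\qquad
D_r=\Delta^{-1}\sum_{\nu}X^{r\nu}\tau_\nu\,\Delta .
\]
Here $\nu$ runs over the vectors $\pm\epsilon_i$, and $\tau_\nu u(X)=u(q^\nu X)$. The first two formulas are consistent for all $\mu\in\IZ^n$, and $\theta$ and $D_r$ preserve $\CH$. Note that $\langle u,1\rangle=u(q^\rho)$.

For an invertible operator $A$ on $\CH$ and $r=(r_1,\dots,r_s)\in\IZ^s$, $s\ge0$, put
\[
\sfp_A(r)=\vt_0^{-(r_1+\dots+r_s)}\,A^{r_1}\chi\,A^{r_2-r_1}\chi\cdots A^{r_s-r_{s-1}}\chi\cdot 1\ \in\CH .
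\]

\begin{lemm}\label{algebra}
$(i)$ The pairing is symmetric and nondegenerate on $\CH$.

$(ii)$ The adjoint of $v^{-r(N-2)}D_r$ is $\vt_0^{-r}\,\theta^r\chi\,\theta^{-r}$.

$(iii)$ The elements $\sfp_\theta(r)$ span $\CH$.

$(iv)$ A self-adjoint operator on $\CH$ which commutes with $\chi$ and fixes $1$ is the identity.
\end{lemm}

{\it Proof.}
$(i)$ The number $\Delta(q^\rho)\langle\chi_\lambda,\chi_\mu\rangle=\sum_w{\rm sgn}(w)q^{(w(\lambda+\rho),\mu+\rho)}$ is symmetric in $\lambda,\mu$. The points $q^{\lambda+\rho}$ are Zariski dense, which gives nondegeneracy.

$(ii)$ By definition $\langle D_ru,\chi_\mu\rangle=\sum_\nu q^{r(\nu,\mu+\rho)}\langle u,\chi_{\mu+\nu}\rangle$. Now use $\chi\chi_\mu=\sum_\nu\chi_{\mu+\nu}$, and the fact that the $\theta$-eigenvalues of $\chi_{\mu+\nu}$ and $\chi_\mu$ have ratio $v\,q^{(\nu,\mu+\rho)}$.

$(iii)$ The span contains $1$ and is stable under $\chi$ and $\theta$. The product $\chi\sfs_\lambda$ is a combination, with positive coefficients, of the $\sfs_\mu$ with $\mu$ obtained from $\lambda$ by adding or removing a box. By the ratio just computed, these have distinct $\theta$-eigenvalues. So all $\sfs_\mu$ lie in the span, by induction on $|\mu|$.

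$(iv)$ Such an operator commutes with the adjoint $D_0$ of $\chi$. One has $D_0\sfs_\lambda=\chi(q^{\lambda+\rho})\sfs_\lambda$, and these eigenvalues are distinct by uniqueness of expansions in base $q\geq3$. Hence the operator is diagonal in the basis $\sfs_\lambda$. The description of $\chi\sfs_\lambda$ shows inductively that all its eigenvalues are $1$.
\hfill $\Box$

\medskip
Call $r$ \emph{$d$-lacunary} if $r_i>2(d+r_1+\dots+r_{i-1})$ for all $i$. An exponential polynomial on $\IZ^s$ which vanishes on all $d$-lacunary tuples vanishes identically. This follows by treating the variables in the order $r_s,\dots,r_1$.

\subsection{Modifications and alternating forms}\label{modforms}

An \emph{orthogonal bundle} on a regular surface will mean a vector bundle of rank $N$ with a nondegenerate symmetric form $B$ which is split at the generic point. On $S$ every orthogonal bundle is isometric to $\CO^N$, by Hensel's lemma and the classification of forms over $k$.

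Let $\CE$ be an orthogonal bundle and $C$ a reduced curve. Let $\xi$ be an isotropic line in the fiber of $\CE$ at each generic point of $C$. At such a point choose a hyperbolic basis $e_{\pm i}$ with $e_1$ lifting $\xi$, and replace $e_1,e_{-1}$ by $f^{-1}e_1,fe_{-1}$. The resulting lattices define a reflexive sheaf $\CE_\xi$, which is an orthogonal bundle equal to $\CE$ away from $C$. It does not depend on the choices. Indeed, let $\CE'\subset \CE$ be the kernel of $B(\cdot,\xi)$ and $\CE'^*$ its dual lattice. At each generic point of $C$ the quotient $\CE'^*/\CE'$ is a hyperbolic plane, and $\CE,\CE_\xi$ correspond to its two isotropic lines.

Now work on $S$, and represent $\xi$ by a vector in $\CE\otimes\CK$. Put
\[
M=B(\CE,\xi)\subset\CK,\qquad I=(R:M).
\]
Since $R$ is Gorenstein, $M\mapsto(R:M)$ is an involution on fractional ideals which reverses relative indices $[\ :\ ]$. The module $\CE'$ is free, and dualizing $0\to\CE'\to\CE\to M\to0$ gives
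\be\label{eq:dualres}
0\to\CE\to\CE'^*\to I\to0 .
\ee
Here $\alpha\in\CE'^*$ maps to the element $i$ with $f\alpha\equiv i\xi$ modulo $f$. The torsion free $R$-module $\CM=\CE'^*/\CE'$ is therefore an extension
\be\label{eq:ext}
0\to M\to\CM\to I\to0 ,
\ee
and $fB$ induces an $R$-valued symmetric form on it. This is the rank two orthogonal sheaf of the introduction.

The two isotropic lines identify $\CM\otimes\CK$ with $\CK\oplus\CK$, carrying the form $\big((g,i),(g',i')\big)\mapsto gi'+g'i$. In these coordinates
\[
\CM=\{(g,i): i\in I,\ g\equiv\phi(i)\bmod M\},\qquad \CE_\xi/\CE'=0\oplus\ker\phi,
\]
for some $R$-linear map $\phi:I\to\CK/M$.

Fix a linear function $\res:\CK/R\to k$ which is nonzero on the one dimensional socle. A submodule of $\CK/R$ killed by $\res$ is zero. Put
\[
\omega_\xi(i,j)=\res\big(i\,\phi(j)\big).
\]
The form on $\CM$ is $R$-valued, so $2i\phi(i)\in R$. Hence $\omega_\xi$ is an alternating form on $I$. Its radical is $\ker\phi$.

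\subsection{The defect}

Let $\pi:Y\to S$ be a composition of point blow-ups. For coherent sheaves $\mathcal F$ on $Y$ and $\mathcal G$ on $S$, identified over the punctured spectrum, put
\[
\ind(\mathcal F:\mathcal G)=[\pi_*\mathcal F:\mathcal G]-\dim R^1\pi_*\mathcal F ,
\]
where the first term is the relative length. This is additive in exact sequences. The \emph{defect} of a bundle $\CW$ on $Y$ is
\[
\df(\CW)=-\ind\big(\CW:(\pi_*\CW)^{**}\big).
\]
It vanishes on pull-backs. By the Leray spectral sequence it is additive under composition of blow-ups.

\begin{lemm}\label{defect}
Suppose the strict transform $\tC\subset Y$ of $C$ is smooth. Let $m_p$ be the multiplicities of the strict transforms of $C$ at the centers $p$ of $\pi$. Let $\CW$ be an orthogonal bundle on $Y$, and use the notation of Section \ref{modforms} for $\CE=(\pi_*\CW)^{**}$. Put $\tM=B(\CW|_{\tC},\xi)$, and let $\CW_\xi$ be the modification along $\tC$. Then
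\[
\df(\CW_\xi)-\df(\CW)=2[\tM:M]-\rk\omega_\xi+\sum_pm_p .
\]
\end{lemm}

{\it Proof.}
Let $\CW'$ be the kernel of $\CW\to\tM$. Since $\tC$ is smooth, $\xi$ lifts locally to an isotropic subbundle of $\CW$. So $\CW_\xi/\CW'$ is the line bundle dual to $\tM$ with values in $\CO(\tC)|_{\tC}$. Multiplication by $f$ identifies $\CO(\tC)|_{\tC}$ with an ideal $\mathfrak d\subset\tR$ of colength $\sum m_p^2$. Thus $\CW_\xi/\CW'=0\oplus\mathfrak d\tM^{-1}$.

Comparing both $\CW$ and $\CW_\xi$ with $\CW'$ gives
\[
\df(\CW_\xi)-\df(\CW)=[\tM:M]-[\mathfrak d\tM^{-1}:\ker\phi].
\]
One has $(R:\tM)=\fc\tM^{-1}$ and $\dim\tR/\fc=2\delta=\sum m_p(m_p-1)$. Therefore
\[
\begin{aligned}
[\mathfrak d\tM^{-1}:\ker\phi]&=[\mathfrak d:\fc]+[(R:\tM):I]+[I:\ker\phi]\\
&=-\sum m_p-[\tM:M]+\rk\omega_\xi .
\end{aligned}
\]
\hfill $\Box$

\subsection{The integrals}

Take $\CE=\CO^N$. A line $\xi\in\CQ(\CK)=\CQ(\tR)$ is represented by a vector in $\tR^N$ which is primitive on every branch. Then $\tR M=\tR$. By duality this condition is equivalent to $I\in\CI(C)$, and $\dim\tR/M=\ell(I)$. Define
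\be\label{eq:c}
c(\xi)=2\ell(I)-\rk\omega_\xi=\df\big((\pi^*\CE)_\xi\big)-\sum_pm_p .
\ee
The second equality is Lemma \ref{defect}, and holds for any $\pi$ as in that lemma. In particular $c(\xi)$ does not depend on the representing vector.

Let $d\xi$ be the $G(\tR)$-invariant measure on $\CQ(\tR)$ of mass $\chi(q^\rho)^b$. Let $L\subset S$ be a smooth curve germ not contained in $C$. Define
\[
J(C)=\int\vt^{\,c(\xi)}d\xi,\qquad
\Phi(C,L)=\int\vt^{\,c(\xi)}\,\big[\pos(\CE|_L,\CE_\xi|_L)\big]\,d\xi\ \in\CH .
\]
The integrands are $G(\CO)$-invariant and the image of $G(\CO)$ is open in $G(\tR)$, so these are finite sums. Three properties are immediate.
\begin{itemize}
\item $J(C)=\langle\Phi(C,L),1\rangle$.
\item $\Phi(C,L)=\chi$ if $C$ is smooth and transverse to $L$.
\item Only classes $[\lambda]$ with $\lambda_1\le C\cdot L$ occur in $\Phi(C,L)$, because $f\CE_\xi\subset\CE$.
\end{itemize}

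\section{Blow-ups and the Kauffman polynomial}\label{skeinsect}

\subsection{A blow-up formula}

Blow up the closed point of $S$, with exceptional curve $E$. Let $C_p$ be the germs of the strict transform of $C$ at the points $p\in E$, and let $e$ be the multiplicity of $C$. The following is proved in Appendix \ref{appendix}.

\begin{prop}\label{blowup}
There is a linear operator $\CN$ on $\CH$, depending only on $q$, $N$ and $\vt$, such that for all $C$
\[
J(C)=\vt^{-e}\Big\langle\CN\prod_p\Phi(C_p,E),\,1\Big\rangle,\qquad
\Phi(C,L)=\vt^{-e}\,\CN\prod_p\Phi(C_p,E),
\]
the second formula for every $L$ not tangent to $C$. The operator $\CN$ is invertible, it fixes $1$, and $\CH$ is a union of finite dimensional $\CN$-stable subspaces.
\end{prop}

\subsection{Adding a highly tangent branch}

Let $L=\{x=0\}$, $d=C\cdot L$ and $L_r=\{x=y^r\}$. Put $T=\vt^2q^{2-N}$, and let $\Gamma_r$ be the operator $[\lambda]\mapsto T^{\lambda_1-r}[\lambda]$.

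\begin{prop}\label{tangent}
If $r>2d$, then
\[
\Phi(C\cup L_r,L)=\chi(q^\rho)\,\Gamma_r\big([r]\cdot\Phi(C,L)\big).
\]
For $\vt=\vt_0$ the right hand side equals $v^{-r(N-2)}D_r\,\Phi(C,L)$.
\end{prop}

{\it Proof.}
Fix the line $\xi$ on $C$, and let $\zeta$ be the isotropic line on $L_r$. The modification along $C\cup L_r$ is $(\CE_\xi)_\zeta$. The lattices $\CE|_{L_r}$ and $\CE_\xi|_{L_r}$ define orders of divisibility $\ord_0,\ord_1$ of vectors, and invariant probability measures $\mu_0,\mu_1$ on $\CQ(k((y)))$. Put $j(\zeta)=\ord_1\zeta-\ord_0\zeta$.

Choose $\pi$ making the strict transform of $C\cup L_r$ smooth. Apply Lemma \ref{defect} to the curve $L_r$ and the bundle $\CW=(\pi^*\CE)_\xi$. An alternating form on a free module of rank one vanishes, so
\[
c(\xi,\zeta)=c(\xi)+2j(\zeta).
\]
The canonical bundle of $\CQ$ is $\CO(2-N)$, hence $d\mu_0=q^{(2-N)j}d\mu_1$. So $\zeta$ has to be integrated against $\chi(q^\rho)\,T^{j}d\mu_1$.

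Lift $\zeta$ to the first vector $e_1$ of a hyperbolic basis of $\CE_\xi$, so that $\ord_1e_1=0$. Let $\Lambda_0,\Lambda_1,\Lambda_2$ be the restrictions to $L$ of $\CE$, $\CE_\xi$, $(\CE_\xi)_\zeta$. Then $\Lambda_2$ is obtained from $\Lambda_1$ by replacing $e_{\pm1}$ with $y^{\mp r}e_{\pm1}$. The measure $\mu_1$ is invariant under the isometries of $\CE_\xi$. Therefore it makes $\Lambda_2$ uniformly distributed among the lattices in position $(r)$ to $\Lambda_1$.

One has $y^d\Lambda_1\subset\Lambda_0\subset y^{-d}\Lambda_1$. So the vector $fe_1\in\CO^N$ has order at most $2d<r$ on $L$. Restrictions to $L$ and to $L_r$ agree modulo $y^r$. Hence $e_1$ has the same order $-j$ relative to $\CE$ on both curves, and $|j|\le d$. It follows that $y^{-r}e_1$ has order $-r-j<-d$ relative to $\Lambda_0$, while the other basis vectors of $\Lambda_2$ have order at least $-d$. Thus $\lambda=\pos(\Lambda_0,\Lambda_2)$ has $\lambda_1=r+j$. This proves the first formula.

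Now let $\vt=\vt_0$, so that $T=q$. Let $W'$ be the stabilizer of $\epsilon_1$ in $W$, and put
\[
\gamma=\prod_{(\alpha,\epsilon_1)=1}\frac{1-q^{-1}X^{-\alpha}}{1-X^{-\alpha}}=q^{1-n}\,\frac{\tau_{\epsilon_1}\Delta}{\Delta}.
\]
Since $W(q^{-1})/W'(q^{-1})=q^{2-N}|\CQ(k)|$, formula \eqref{eq:macdonald} gives
\[
\chi(q^\rho)\,[r]\cdot\Phi=q^{(n-1)(1-r)}\sum_{w\in W/W'}w\big(\gamma\,X_1^r\,\Phi\big),\qquad \Phi=\Phi(C,L).
\]
The polynomial $\Phi$ has degree at most $d$ in each $X_i^{\pm1}$. So it is a combination of terms $X_1^{i}R'_{\lambda'}$ with $|i|\le d$ and $\lambda'_1\le d$, where $R'_{\lambda'}$ is the polynomial \eqref{eq:macdonald} for $D_{n-1}$ in $X_2,\dots,X_n$. The coweight $(r+i,\lambda')$ is dominant, and
\[
\sum_{w\in W/W'}w\big(\gamma X_1^{r+i}R'_{\lambda'}\big)=R_{(r+i,\lambda')}.
\]
The operator $\Gamma_r$ multiplies this term by $q^i$. In other words it replaces $\Phi$ by $\tau_{\epsilon_1}\Phi$ inside the sum. The result is $q^{-r(n-1)}D_r\Phi$.
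\hfill $\Box$

\medskip
For $0<r_1<\dots<r_s$ put $L(r)=L_{r_1}\cup\dots\cup L_{r_s}$. Suppose $\vt=\vt_0$ and $r$ is $d$-lacunary. Iterating Proposition \ref{tangent} and using Lemma \ref{algebra}$(ii)$ yields
\be\label{eq:test}
J\big(C\cup L(r)\big)=\big\langle\Phi(C,L),\,\sfp_\theta(r)\big\rangle .
\ee

\subsection{Blowing down is the ribbon twist}

\begin{prop}\label{twist}
If $\vt=\vt_0$, then $\CN=\theta$.
\end{prop}

{\it Proof.}
Let $L^\top$ and $L^\top(r)$ be the images of $L$ and $L(r)$ under $x\leftrightarrow y$. A blow-up lowers every $r_i$ by one. A branch with $r_i=1$ separates from the others and contributes a factor $\chi$. So Proposition \ref{blowup} gives
\[
\Phi(L^\top(r),L)=\Phi(L(r),L^\top)=\sfp_\CN(r).
\]

Let $r\in\IZ^s$ be $s'$-lacunary and let $r'\in\IZ^{s'}$ be $s$-lacunary. Then $J(L^\top(r)\cup L(r'))$ can be computed from \eqref{eq:test} using either coordinate axis. This gives
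\be\label{eq:symmetry}
\langle\sfp_\CN(r),\sfp_\theta(r')\rangle=\langle\sfp_\theta(r),\sfp_\CN(r')\rangle .
\ee
By the last assertion of Proposition \ref{blowup}, both sides are exponential polynomials in $r$ and in $r'$. Hence \eqref{eq:symmetry} holds for all integer tuples.

By \eqref{eq:symmetry} and Lemma \ref{algebra}$(i)$, $(iii)$, every linear relation among the $\sfp_\theta(r)$ also holds among the $\sfp_\CN(r)$. So $\sfp_\theta(r)\mapsto\sfp_\CN(r)$ defines an operator $\Psi$ on $\CH$, and $\Psi$ is self-adjoint with $\Psi1=1$. The identities
\[
\sfp_A(0,r_1,\dots,r_s)=\chi\,\sfp_A(r),\qquad \sfp_A(r_1+1,\dots,r_s+1)=\vt_0^{-s}A\,\sfp_A(r)
\]
show that $\Psi\chi=\chi\Psi$ and $\Psi\theta=\CN\Psi$. Lemma \ref{algebra}$(iv)$ gives $\Psi=1$, and therefore $\CN=\theta$.
\hfill $\Box$

\subsection{Comparison with quantum invariants}

We use the following standard facts \cite{Turaev,RT,RJ}. At $a=\vt_0^{-1}$ the invariant $\mathsf D$ is the Reshetikhin-Turaev invariant of the vector representation $V$ of $U_v(\mathfrak{so}_N)$. The irreducible module $V_\lambda$ has quantum dimension $\chi_\lambda(q^\rho)$ and twist $v^{(\lambda,\lambda+2\rho)}$. The positive Hopf link colored by $V_\lambda,V_\mu$ has invariant $\langle\chi_\lambda,\chi_\mu\rangle$. For a braid $\beta$ on $d$ strands put
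\[
\CS(\beta)=\sum_\lambda{\rm Tr}\big(\beta\,|\,\Hom(V_\lambda,V^{\otimes d})\big)\,\chi_\lambda\ \in\CH .
\]
The invariant of a satellite with pattern $\beta$ is obtained by coloring the companion with $\CS(\beta)$. Placing braids side by side multiplies their classes, and a positive full twist acts by $\vt_0^{-d}\theta$.

For a pair $(C,L)$ take a complex pair of the same type, with $L=\{x=0\}$. The roots of $f(x,\cdot)$ over a small circle $|x|=\epsilon$ form a braid $\beta_{C,L}$. It has $d=C\cdot L$ strands, writhe $2\delta-b+d$, and closure $K_C$. Put
\[
\CS(C,L)=\vt_0^{\,b-d}\,\CS(\beta_{C,L}),\qquad J^{sk}(C)=\vt_0^{2\delta}F_{K_C}(\vt_0^{-1},z)=\langle\CS(C,L),1\rangle .
\]
These satisfy the same relations as $\Phi$ and $J$, as follows.

First, suppose $L$ is not tangent to $C$. The substitution $y=xt$ shows that $\beta_{C,L}$ is a full twist times the braids $\beta_{C_p,E}$ placed side by side. Hence
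\be\label{eq:skblowup}
\CS(C,L)=\vt_0^{-e}\,\theta\prod_p\CS(C_p,E).
\ee
In particular $\CS(L(r),L^\top)=\sfp_\theta(r)$.

Second, suppose $d<\alpha<r_1$, and consider a small polydisc $|x|\le\epsilon^\alpha$, $|y|\le\epsilon$. The curve $C$ leaves it through the face $|x|=\epsilon^\alpha$, and $L(r)$ leaves it through the face $|y|=\epsilon$. So the link of $C\cup L(r)$ is the satellite of the positive Hopf link with patterns $\beta_{C,L}$ and $\beta_{L(r),L^\top}$. The Hopf clasp adds $2ds$ to the writhe, and $\delta(C\cup L(r))=\delta(C)+\delta(L(r))+ds$. Therefore
\be\label{eq:sktest}
J^{sk}\big(C\cup L(r)\big)=\big\langle\CS(C,L),\,\sfp_\theta(r)\big\rangle .
\ee

{\it Proof of Theorem \ref{hecke}.}
Let $\vt=\vt_0$, and let $\kappa(C)$ be the sum of the $\delta$-invariants of the branches of $C$. We prove $J(C)=J^{sk}(C)$ by induction on $\kappa(C)$.

Suppose first that all branches are smooth and transverse to $L$. Then the same holds for each pair $(C_p,E)$. Propositions \ref{blowup} and \ref{twist} and equation \eqref{eq:skblowup} give $\Phi(C,L)=\CS(C,L)$ by induction on $\delta$, starting from a single branch. The first formula of Proposition \ref{blowup} then gives $J=J^{sk}$ whenever $\kappa=0$.

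Assume $J=J^{sk}$ for all curves with $\kappa\le\kappa_0$. Let $C$ be such a curve and $L\not\subset C$ any smooth germ. Adding $L(r)$ does not change $\kappa$. So by \eqref{eq:test} and \eqref{eq:sktest}, the difference $\Phi(C,L)-\CS(C,L)$ is orthogonal to $\sfp_\theta(r)$ for all $d$-lacunary $r$, and hence for all $r$. By Lemma \ref{algebra} it vanishes.

If now $\kappa(C)=\kappa_0+1$, then every $C_p$ has $\kappa(C_p)\le\kappa_0$. Thus $\Phi(C_p,E)=\CS(C_p,E)$ for all $p$. Propositions \ref{blowup} and \ref{twist} and equation \eqref{eq:skblowup} give $J(C)=J^{sk}(C)$.
\hfill $\Box$

\section{Counting ideals with alternating forms}\label{countsect}

\subsection{Symmetric tensors and alternating forms}

Let $M$ be a fractional ideal, $I=(R:M)$ and $\overline M=M/\fm M$. The pairing $(g,\sigma)\mapsto\res(g\sigma)$ identifies $(I:\fm)/I$ with the dual of $\overline M$. Let $\mathsf T(M)$ be the kernel of the multiplication map $\Sym^2_RM\to M^2$, which is the torsion submodule. Since $q$ is odd, we identify $\Sym^2M$ with the symmetric part of $M\otimes M$. For $\xi\in M^N$ put
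\[
\eta(\xi)=\sum_{i,j}B_{ij}\,\xi_i\otimes\xi_j\ \in\Sym^2M .
\]
Then $\xi$ is isotropic if and only if $\eta(\xi)\in\mathsf T(M)$.

\begin{lemm}\label{tensors}
$(i)$ $\dim\mathsf T(M)=\dim\wedge^2I=2[M:R]-[M^2:R]$.

$(ii)$ There is a bijection $\partial$ from the alternating forms on $I$ to $\mathsf T(M)$, such that $\partial\omega_\xi=\eta(\xi)$ for every isotropic $\xi$ whose entries generate $M$.

$(iii)$ The image of $\partial\omega$ in $\Sym^2\overline M$, viewed as a quadratic form on $(I:\fm)/I$, is $\bar\omega$ up to a nonzero scalar.
\end{lemm}

{\it Proof.}
$(i)$ Take a free resolution $0\to P_1\to P_0\to M\to0$ over $\CO$. Its dual resolves $I$. The part of $M\otimes^L_\CO M$ invariant under the transposition is
\be\label{eq:symcomplex}
\wedge^2P_1\to P_1\otimes P_0\to\Sym^2P_0 .
\ee
One has $\Tor_2^\CO(M,M)=0$. The module $\Tor_1^\CO(M,M)\subset P_1\otimes M$ is torsion free over $R$, and the transposition acts on it by $-1$ at the generic points of $C$, hence everywhere. So \eqref{eq:symcomplex} resolves $\Sym^2M$. Dualizing gives $\Ext^2_\CO(\Sym^2M,\CO)=\wedge^2I$. By local duality this module has the same length as $\mathsf T(M)$.

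Put $\iota(M)=[M^2:R]+\dim\mathsf T(M)$, and let $M_1\subset M$ have colength one. Then $\iota(M)-\iota(M_1)$ is the Euler characteristic of the invariant part of the cone of $M_1\otimes^LM_1\to M\otimes^LM$. This invariant part is built from $M_1\otimes^Lk$ and the invariant part of $k\otimes^Lk$. The first has Euler characteristic $0$, because $M_1$ has rank zero over $\CO$. The second consists of $\Tor_0(k,k)$ and $\Tor_2(k,k)$, and has Euler characteristic $2$. Since $\iota(R)=0$, it follows that $\iota(M)=2[M:R]$.

$(ii)$ One has $\CK/M=\Hom_R(I,\CK/R)$. So an alternating form can be written uniquely as $\res(i\phi(j))$ with $\phi\in\Hom_R(I,\CK/M)$. Let
\[
\partial\omega\in\Ext^1_\CO(I,M)=M\otimes M
\]
be the class of the pull-back of $0\to M\to\CK\to\CK/M\to0$ along $\phi$. If $\partial\omega=0$, then $\phi$ is multiplication by an element of $\CK$. In that case $\omega$ is symmetric as well as alternating, hence zero. So the linear map $\partial$ is injective.

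For $\omega=\omega_\xi$ this pull-back is \eqref{eq:ext}. That extension is also the push-out of \eqref{eq:dualres} along $B(\cdot,\xi):\CE\to M$, whose class is $\eta(\xi)$. Thus $\partial\omega_\xi=\eta(\xi)$. Any element of $\mathsf T(M)$ is a sum $\sum g_ig_i'$ in which the $g_i$ generate $M$, after adding terms with $g_i'=0$. So it has the form $\eta(\xi)$ for some $N$. Hence the image of $\partial$ contains $\mathsf T(M)$, and by $(i)$ it equals $\mathsf T(M)$.

$(iii)$ By the proof of $(ii)$ we may assume $\omega=\omega_\xi$. For $\sigma\in(I:\fm)$ choose lifts $\alpha_1,\alpha_2\in\CM$ of $y\sigma,x\sigma$. Then $g=x\alpha_1-y\alpha_2$ lies in $M$, and its class in $\overline M$ does not depend on the lifts. We compute $\res(g\sigma)$ in two ways.

In terms of $\phi$ it equals $\omega(x\sigma,y\sigma)-\omega(y\sigma,x\sigma)=2\bar\omega(\sigma)$.

Alternatively, take the lifts in $\CE'^*$. Then $f\alpha_1$ and $f\alpha_2$ lift the vectors $y\sigma\xi$ and $x\sigma\xi$ of $R^N$. So the $i$-th coordinate of $x\alpha_1-y\alpha_2\in\CE$, taken modulo $\fm$, is the image of $\sigma\xi_i$ under the Koszul isomorphisms
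\[
(R:\fm)/R\simeq\Tor_1^\CO(R,k)\simeq k .
\]
This composite is a nonzero multiple of $\res$. Hence $\res(g\sigma)$ is a fixed nonzero multiple of $\sum B_{ij}\res(\sigma\xi_i)\res(\sigma\xi_j)$, which is the value of $\eta(\xi)$ on $\sigma$.
\hfill $\Box$

\subsection{Evaluation of the integral}

Let $m=\dim\overline M$, and let $\bar\eta$ be a quadratic form on $\overline M^*$. Define $h$ and $\varepsilon$ for $\bar\eta$ as in Section \ref{mainsect}. For $n>m$, the number of injective isometries of $(\overline M^*,\bar\eta)$ into $(k^N,B)$ is $q^{Nm-m(m+1)/2}\,\sw_N(\bar\eta)$, where
\be\label{eq:kitaoka}
\sw_N(\bar\eta)=(1-q^{-n})(1+\varepsilon q^{h-n})\prod_{1\le j<h}(1-q^{2j-2n}).
\ee
This is classical \cite[Sect.~1.3]{Kitaoka}. It follows from Witt's theorem, by first embedding a nondegenerate complement of the radical and then counting totally isotropic frames orthogonal to it. Note that \eqref{eq:kitaoka} is \eqref{eq:weight} at $a=v^{1-N}$, and that it does not change when $\bar\eta$ is rescaled.

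\begin{lemm}\label{density}
Restrict the Haar probability measure of $M^N$ to the tuples which generate $M$. Its image under $\eta$ is $\sw_N(\bar\eta)\,d\eta$, where $d\eta$ is the Haar probability measure of $\Sym^2M$ and $\bar\eta$ is the reduction of $\eta$.
\end{lemm}

{\it Proof.}
Modulo $\fm$ this is the count above. For $j\geq1$, adding $\xi'\in\fm^jM^N$ to $\xi$ changes $\eta(\xi)$ by $2\sum B_{il}\,\xi_i\xi'_l$ modulo $\fm^{j+1}\Sym^2M$. Since the $\xi_i$ generate $M$, this is a surjective linear function of $\xi'$ with values in $\fm^j\Sym^2M/\fm^{j+1}\Sym^2M$. Induction on $j$ shows that $\eta$ is equidistributed in its residue class.
\hfill $\Box$

\medskip
{\it Proof of Proposition \ref{count}.}
Consider the vectors in $\tR^N$ which are primitive on every branch. Restrict the Haar probability measure to those with $B(\xi,\xi)\in U$, divide by ${\rm vol}(U)$, and let the open subgroup $U\subset\tR$ shrink to zero. The limit is a $G(\tR)$-invariant measure on the isotropic cone, of mass $\big((q-1)|\CQ(k)|q^{1-N}\big)^b$. Multiplying it by $(q^n/(q-1))^b$ and pushing it forward to $\CQ(\tR)$ gives $d\xi$.

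Fix the module $M$ generated by the entries of $\xi$, and put $\ell=\dim\tR/M$. Then $M^N$ has volume $q^{-N\ell}$. Take $U=\fm^jM^2$ with $j$ so large that $\fm^j\Sym^2M$ is torsion free. The preimage of $U$ in $\Sym^2M$ is a union of cosets of $\fm^j\Sym^2M$, one through each element of $\mathsf T(M)$. The ratio of the $d\eta$-volume of a coset to ${\rm vol}(U)$ is
\[
\frac{|\tR/M^2|}{|\mathsf T(M)|}=q^{\,\delta-2[M:R]}=q^{2\ell-\delta},
\]
by Lemma \ref{tensors}$(i)$.

Lemmas \ref{density} and \ref{tensors} now show that the vectors giving a prescribed pair $(I,\omega)$ have measure $q^{(2-N)\ell-\delta}\,\sw_N(\bar\omega)$. By \eqref{eq:c},
\[
J(C)=\Big(\frac{q^n}{q-1}\Big)^bq^{-\delta}\sum_{I,\omega}\big(\vt^2q^{2-N}\big)^{\ell(I)}\,\vt^{-\rk\omega}\,\sw_N(\bar\omega).
\]
This is the claim, because $qa^2/T=\vt^{-2}$ when $a=v^{1-N}$ and $T=\vt^2q^{2-N}$.
\hfill $\Box$

\medskip
This completes the proof of Theorem \ref{main}.

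\medskip
{\it Proof of Corollary \ref{knots}.}
The group $\tR^\times$ acts on the modules $M=(R:I)$, $I\in\CI(C)$, and preserves the inner sum in \eqref{eq:main}. Since $\tR$ is local and $M$ contains a unit, $M$ contains the fraction $q^{-\ell(I)}$ of all units. So the sum may be restricted to the modules with $1\in M$, at the cost of a further factor $q^{\ell(I)}$. These correspond to the ideals $\fc\subseteq I\subseteq R$, for which $\ell(I)=\delta-\dim R/I$.
\hfill $\Box$

\subsection{Refined and motivic invariants}

{\it Proof of Theorem \ref{refined}.}
By Proposition \ref{count} it suffices to show that, for fixed $q$ and $N$, the Laurent polynomial $J(C)$ in $\vt$ depends only on the type of $C$. We repeat the induction on $\kappa$ from the proof of Theorem \ref{hecke}. The case $\kappa=0$ and the passage from the $\Phi(C_p,E)$ to $J(C)$ use only Proposition \ref{blowup}, which holds for all $\vt$. It remains to recover $\Phi(C,L)$ from the integrals $J(C\cup L(r))$. The type of $C\cup L(r)$ is determined by $r$ and the type of the pair $(C,L)$.

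The element $\Phi(C,L)$ lies in the finite dimensional span of the $[\lambda]$ with $\lambda_1\le d$. By Proposition \ref{tangent}, for $d$-lacunary $r$ the integral $J(C\cup L(r))$ is the value on $\Phi(C,L)$ of a linear functional on this space. The functional does not depend on $C$, and its coefficients are Laurent polynomials in $\vt$. At $\vt=\vt_0$ these functionals separate points, by \eqref{eq:test} and Lemma \ref{algebra}. Hence they also do so over $\IR(\vt)$.
\hfill $\Box$

\medskip
{\it Proof of Corollary \ref{motivic}.}
For $c,c'\in\fc$ and $i,j\in I$, the element $cc'(i\wedge j)=c'\wedge cij$ is both symmetric and skew in $i,j$. So $\fc^2$ kills $\wedge^2I$. The sets $X$ and $\widehat X$ are therefore defined by linear algebra in the finite dimensional module $(\tR:\fm)/\fc^3$.

By finite determinacy we may assume $f$ is a polynomial. Spread out $f$, an embedded resolution, this module and the sets $X,\widehat X$ over a finitely generated ring containing $1/2$. After localizing, every specialization to a finite field is a split germ of the same type, and $X,\widehat X$ specialize to the corresponding sets. The sum of $\varepsilon$ over $X(\IF_q)$ is $|\widehat X(\IF_q)|-|X(\IF_q)|$.

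Write the double sum in \eqref{eq:main} as a polynomial in $av$. Each coefficient is the point count of a $\IZ[\IL^{\pm1}]$-linear combination of the classes $[X],[\widehat X]$. By Theorem \ref{main} it is a fixed Laurent polynomial in $q$ for all specializations. Katz's theorem \cite[Appendix]{HRV} states that a class in the Grothendieck ring whose point counts are given by a polynomial $P(q)$ has Hodge-Deligne polynomial $P(xy)$. Applying it after clearing powers of $\IL$ proves the corollary.
\hfill $\Box$

\subsection{Examples}\label{examples}

For the node, $\CI(C)$ consists of $\fc$ and $q-1$ modules isomorphic to $R$, the latter with $\ell=1$. On $\fc$ the zero form has $h=2$, and the $q-1$ nonzero forms have rank $2$, $h=1$ and $\varepsilon=1$. Theorem \ref{main} gives $F_\circ\cdot\big(a^2+(a-a^3)(z+z^{-1})\big)$, the value on the Hopf link.

For $x=s^3$, $y=s^4$ the conductor is $\fm^2$. The table lists the number of forms with given $(\rk\omega,h)$. Here $\varepsilon=1$ whenever $h$ is an integer.
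\[
\begin{array}{l|l}
I & \text{forms}\\ \hline
R & (0,1):1\\
\fm & (0,2):1,\quad (2,\tfrac32):q-1\\
(x+cy,\,y^2),\ c\in k & (0,2):1,\quad (2,2):q-1\\
(y,\,x^2) & (0,2):1,\quad (2,2):q-1,\quad (4,\tfrac32):q^2-q\\
\fm^2 & (0,3):1,\quad (2,\tfrac52):q-1,\quad (2,2):q^2-q,\quad (2,\tfrac32):q^3-q^2
\end{array}
\]
Corollary \ref{knots} gives
\[
F_\circ\cdot a^6\Big((1-a^2)\big(z^6+6z^4+10z^2+5+a(z^5+5z^3+5z)\big)+a^4\Big),
\]
the known Kauffman polynomial of the $(3,4)$ torus knot.

\appendix
\section{The blow-up formula}\label{appendix}

This appendix proves Proposition \ref{blowup}. Let $\pi:Y\to S$ be the blow-up of the closed point, so that $E\simeq\mathbb P^1$ and $\CO(-E)|_E=\CO(1)$. The main point is that a random modification on $Y$ has a law which depends only on its restriction to $E$.

\subsection{Random bundles on the blow-up}

Let $\Sigma\subset E(k)$ be a nonempty finite set, and let $\CO_p$ be the completed local ring of $Y$ at $p\in\Sigma$. Suppose given, for each $p$, a curve germ $f_p=0$ not containing $E$ and an element $g_p\in G(\CO_p[1/f_p])$. The lattices $g_p\CO_p^N$ define a modification $\CW(g)$ of the trivial orthogonal bundle on $Y$. Every modification along such germs has this form. Let $u_p\in G(\CO_p)$ be independent Haar random elements of the subgroups congruent to $1$ along $E$.

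\begin{lemm}\label{uniform}
The law of the isomorphism class of $\CW(ug)$ depends only on the isomorphism class of the orthogonal bundle $\CW(g)|_E$.
\end{lemm}

{\it Proof.}
Choose $j_0$ such that $H^1(E,{\rm ad}\,\CW(g)|_E\otimes\CO(j))=0$ for all $j\geq j_0$. Let $E'$ be the thickening $j_0E$. For bundles with this restriction to $E$, an isomorphism on $E'$ extends to all thickenings, and then to $Y$ by Grothendieck's existence theorem. So we may work on $E'$. Adding a point with $g_p=1$ to $\Sigma$ changes nothing, so any two tuples may be assumed to have the same $\Sigma$.

Let $A_p$ be the completed local ring of $E'$ at $p$, let $A_p^\circ$ be its total ring of fractions, and let $A^{out}=H^0(E'\setminus\Sigma,\CO)$. Let $\mathbb U\subset\prod_pG(A_p^\circ)$ be the kernel of restriction to $E$. It is a locally compact nilpotent group, hence unimodular. It contains the compact open subgroup $\mathbb K=\mathbb U\cap\prod G(A_p)$ and the discrete subgroup $\Gamma=\mathbb U\cap G(A^{out})$.

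Since $H^1(E,\CO(j))=0$ for $j\geq1$, successive approximation gives $\mathbb U=\Gamma\,\mathbb K$. So $\mathbb K$ acts transitively on $\Gamma\backslash\mathbb U$, and the coset $\Gamma u$ is distributed according to the $\mathbb U$-invariant probability measure. The isomorphism class of $\CW(ug)$ depends only on this coset.

Suppose $\CW(g')|_E\simeq\CW(g)|_E$. Since $G$ is smooth and $E\setminus\Sigma$ is affine, we can write $g'=\gamma\,u_0\,g\,\gamma'$ with $\gamma\in G(A^{out})$, $u_0\in\mathbb U$ and $\gamma'\in\prod G(A_p)$. Then
\[
\CW(ug')\simeq\CW(\gamma^{-1}u\gamma\,u_0\,g).
\]
The element $\gamma$ normalizes $\mathbb U$ and $\Gamma$. So $u\mapsto\gamma^{-1}u\gamma u_0$ preserves the invariant probability measure on $\Gamma\backslash\mathbb U$.
\hfill $\Box$

\medskip
By the theorem of Grothendieck and Harder \cite{Harder}, $\CW(g)|_E$ is isomorphic to $\CO(\mu)=\bigoplus_i\big(\CO(\mu_i)\oplus\CO(-\mu_i)\big)$ for a unique partition $\mu$. Let $P_\mu$ be the corresponding law in Lemma \ref{uniform}. It is invariant under the automorphisms of $S$, because these preserve the construction and fix the isomorphism class of $\CO(\mu)$.

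For $p\in E(k)$, the algebra $\CH$ acts by modification at $p$ on measures on the set of classes $\CO(\mu)$. This action does not depend on $p$, since $PGL_2(k)$ is transitive on $E(k)$ and fixes every class. Let $\delta_0$ be the point mass at the trivial bundle. For $\varphi\in\CH$ put $P_\varphi=\sum_\mu(\varphi\cdot\delta_0)(\mu)\,P_\mu$, and define
\be\label{eq:N}
\CN\varphi=\int\vt^{\,\df(\CW)}\,\Big[\pos\big(\CW|_{L'},\,(\pi_*\CW)^{**}|_L\big)\Big]\,dP_\varphi(\CW).
\ee
Here $L\subset S$ is a smooth germ and $L'\simeq L$ is its strict transform. The automorphisms of $S$ are transitive on smooth germs, so $\CN$ does not depend on $L$. Clearly $\CN1=1$.

\subsection{Proof of the formula}

Write $\xi=(\xi_p)_p$ according to the germs $C_p$, so that $d\xi=\prod_pd\xi_p$. Let $\CW$ be the modification of $\pi^*\CE$ along the strict transform of $C$. Then $(\pi_*\CW)^{**}=\CE_\xi$. By \eqref{eq:c} and additivity of the defect,
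\[
c(\xi)=\df(\CW)-e+\sum_pc(\xi_p).
\]

Consider the measure $\prod_p\vt^{c(\xi_p)}d\xi_p$. It is invariant under $\prod_pG(\CO_p)$. Under this measure, $\CW|_E$ is obtained from the trivial bundle by independent modifications at the points $p$, distributed according to $\Phi(C_p,E)$. So $\CW|_E$ is distributed according to $\varphi\cdot\delta_0$, where $\varphi=\prod_p\Phi(C_p,E)$. By invariance and Lemma \ref{uniform}, $\CW$ itself is distributed according to $P_\varphi$.

Taking the total mass in \eqref{eq:N} gives the formula for $J(C)$. If $L$ is not tangent to $C$, then $L'$ misses the strict transform of $C$. Hence $\CW|_{L'}=\CE|_L$, and \eqref{eq:N} gives the formula for $\Phi(C,L)$.

\subsection{Triangularity}

It remains to prove the last sentence of Proposition \ref{blowup}. Put $d_j(\lambda)=\lambda_1+\dots+\lambda_j$, and write $\nu\le\lambda$ if $d_j(\nu)\le d_j(\lambda)$ for all $j\le n$. Each $\lambda$ has finitely many predecessors. So it suffices to show that $\CN[\lambda]$ is a combination of classes $[\nu]$ with $\nu\le\lambda$, in which $[\lambda]$ has positive coefficient.

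Take $L=\{x=0\}$ and $t=y/x$. Let $C'=\{t=0\}$, and let $p$ be the point $C'\cap E$. The law $P_{[\lambda]}$ is that of $\CW=\CW(g\,t^\lambda)$, with $g$ Haar random in $G(\CO_p)$. One has
\[
\wedge^j\CW\subset\wedge^j\CO_Y^N\otimes\CO\big(d_j(\lambda)\,C'\big),
\]
and this inclusion remains injective on $E$. Since $C'\cdot E=1$, it follows that $H^0(E,\wedge^j\CW(iE)|_E)=0$ for $i>d_j(\lambda)$. So a section of $\wedge^j\CW$ over $Y\setminus E$ has a pole of order at most $d_j(\lambda)$ along $E$. Apply this to a basis of $\wedge^j(\pi_*\CW)^{**}$ and restrict to $L'$. The relative position $\nu$ in \eqref{eq:N} then satisfies $d_j(\nu)\le d_j(\lambda)$.

Finally, let $g\equiv1$ modulo $(x^i,t^i)$ with $i$ large. This event has positive probability. The bundle $\CW$ then agrees with $\CW(t^\lambda)$ on the thickening $iE$, so the two are isomorphic. For $\CW(t^\lambda)$ one has $(\pi_*\CW)^{**}=y^\lambda\CO^N$, and therefore $\nu=\lambda$. All weights in \eqref{eq:N} are positive, so $[\lambda]$ has positive coefficient in $\CN[\lambda]$.
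\hfill $\Box$

\begin{thebibliography}{99}

\bibitem{AS} M.~Aganagic and K.~Schaeffer. Orientifolds and the refined topological string. arXiv:1202.4456.

\bibitem{BFM} V.~Bouchard, B.~Florea and M.~Mari\~no. Topological open string amplitudes on orientifolds. arXiv:hep-th/0411227.

\bibitem{BK} A.~Braverman and D.~Kazhdan. The spherical Hecke algebra for affine Kac-Moody groups I. {\em Ann. of Math.} 174 (2011).

\bibitem{Campillo} A.~Campillo. {\em Algebroid curves in positive characteristic}. Lecture Notes in Math. 813, Springer, 1980.

\bibitem{ChJones} I.~Cherednik. Jones polynomials of torus knots via DAHA. {\em Int. Math. Res. Not.} (2013).

\bibitem{ChInst} I.~Cherednik. Instanton slices and their superpolynomials. arXiv:2607.25666.

\bibitem{CP} I.~Cherednik and I.~Philipp. DAHA and plane curve singularities. {\em Algebr. Geom. Topol.} 18 (2018).

\bibitem{DHS} D.-E.~Diaconescu, Z.~Hua and Y.~Soibelman. HOMFLY polynomials, stable pairs and motivic Donaldson-Thomas invariants. arXiv:1202.4651.

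\bibitem{DSV} D.-E.~Diaconescu, V.~Shende and C.~Vafa. Large $N$ duality, Lagrangian cycles, and algebraic knots. {\em Comm. Math. Phys.} 319 (2013).

\bibitem{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot. Langlands reciprocity for algebraic surfaces. {\em Math. Res. Lett.} 2 (1995).

\bibitem{GW} S.~Gukov and J.~Walcher. Matrix factorizations and Kauffman homology. arXiv:hep-th/0512298.

\bibitem{Harder} G.~Harder. Halbeinfache Gruppenschemata \"uber vollst\"andigen Kurven. {\em Invent. Math.} 6 (1968).

\bibitem{HRV} T.~Hausel and F.~Rodriguez-Villegas. Mixed Hodge polynomials of character varieties, with an appendix by N.~M.~Katz. {\em Invent. Math.} 174 (2008).

\bibitem{Kapranov} M.~Kapranov. Double affine Hecke algebras and 2-dimensional local fields. {\em J. Amer. Math. Soc.} 14 (2001).

\bibitem{Kauffman} L.~Kauffman. An invariant of regular isotopy. {\em Trans. Amer. Math. Soc.} 318 (1990).

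\bibitem{Kitaoka} Y.~Kitaoka. {\em Arithmetic of quadratic forms}. Cambridge Univ. Press, 1993.

\bibitem{KT} O.~Kivinen and M.-T.~Trinh. The Hilb-vs-Quot conjecture. arXiv:2310.19633.

\bibitem{MacSph} I.~G.~Macdonald. {\em Spherical functions on a group of $p$-adic type}. Publ. Ramanujan Inst. 2, 1971.

\bibitem{MacSym} I.~G.~Macdonald. {\em Symmetric functions and Hall polynomials}. Second edition, Oxford Univ. Press, 1995.

\bibitem{Marino} M.~Mari\~no. String theory and the Kauffman polynomial. {\em Comm. Math. Phys.} 298 (2010).

\bibitem{Maulik} D.~Maulik. Stable pairs and the HOMFLY polynomial. {\em Invent. Math.} 204 (2016).

\bibitem{Ob} A.~Oblomkov. Motivic polynomiality and elliptic Hall operators for plane branches. arXiv:2612.10126.

\bibitem{ORS} A.~Oblomkov, J.~Rasmussen and V.~Shende. The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link. {\em Geom. Topol.} 22 (2018).

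\bibitem{OS} A.~Oblomkov and V.~Shende. The Hilbert scheme of a plane curve singularity and the HOMFLY polynomial of its link. {\em Duke Math. J.} 161 (2012).

\bibitem{RT} N.~Reshetikhin and V.~Turaev. Ribbon graphs and their invariants derived from quantum groups. {\em Comm. Math. Phys.} 127 (1990).

\bibitem{RJ} M.~Rosso and V.~Jones. On the invariants of torus knots derived from quantum groups. {\em J. Knot Theory Ramifications} 2 (1993).

\bibitem{SV} S.~Sinha and C.~Vafa. $SO$ and $Sp$ Chern-Simons at large $N$. arXiv:hep-th/0012136.

\bibitem{Su} T.~Su. A counterexample to the Oblomkov-Rasmussen-Shende conjecture. arXiv:2612.49281.

\bibitem{Turaev} V.~Turaev. The Yang-Baxter equation and invariants of links. {\em Invent. Math.} 92 (1988).

\bibitem{Wahl} J.~Wahl. Second Chern class and Riemann-Roch for vector bundles on resolutions of surface singularities. {\em Math. Ann.} 295 (1993).

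\bibitem{Yoshioka} K.~Yoshioka. The Betti numbers of the moduli space of stable sheaves of rank 2 on $\mathbb P^2$. {\em J. Reine Angew. Math.} 453 (1994).

\end{thebibliography}
\end{document}
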